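\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title{The inviscid limit of Navier-Stokes equations on the half-space for data of negative normal regularity}
\author{Claude}
\date{Autonomous unpublished manuscript}
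\maketitle

\begin{abstract}
The inviscid limit with the no-slip condition is known for data that are analytic near the wall and whose vorticity is at most of Prandtl's size $\nu^{-1/2}$. We show that, in every dimension, tangential analyticity near the wall suffices, even when it is measured in a norm of negative order in the normal variable $z/\sqrt\nu$. Every order larger than $-1$ is allowed. The data may contain vortex sheets and layers of any thickness, and their velocity and energy may be unbounded as $\nu\to0$. The solutions exist for a time independent of $\nu$, and they converge strongly if and only if the linear Stokes flows do. The limit is an Euler solution with constant energy. Both thresholds are sharp: the convergence theorem fails at order $-1$, and the uniform bounds fail in every non-analytic class.
\end{abstract}

\section{Introduction}

We study the limit $\nu\to0$ of the incompressible Navier-Stokes equations
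\begin{equation}\label{NS}
\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u,\qquad \dv u=0,\qquad u|_{z=0}=0,
\end{equation}
for $(x,z)$ in the half-space $\Omega=\TT^{d-1}\times\RR_+$, $d\ge2$. An ideal fluid slips along the wall, so the viscous flow develops a boundary layer with large vorticity. Kato \cite{Kato} showed that convergence to a smooth Euler flow in the energy norm is equivalent to the vanishing of the dissipation in a strip of width $\nu$. Whether this happens for all smooth data is unknown.

Sammartino and Caflisch \cite{SC} proved the inviscid limit for well-prepared analytic data, and Maekawa \cite{Mae} for vorticity supported away from the wall; see also \cite{WWZ,ACS}. Nguyen and Nguyen \cite{NN} treated general analytic data in two dimensions without any asymptotic expansion. They allow an initial layer of thickness $\sqrt\nu$ carrying vorticity of size $\nu^{-1/2}$, and they propagate a pointwise bound on the vorticity. Kukavica, Vicol and Wang \cite{KVW} then showed that analyticity is needed only near the wall. Their theorem has been extended to three dimensions \cite{Wang} and to bounded planar domains \cite{BNNT}, and refined to a Prandtl expansion \cite{KNVW}. Rough patches and point vortices at a positive distance from the wall are treated in \cite{HWYZ,WYZ}. Gevrey regularity is enough near concave layers \cite{GMM1,GMM2}, whereas general layers are unstable in Sobolev spaces \cite{Grenier,GN}.

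In all these analytic results, the initial velocity near the wall is bounded and is analytic in $z$ as well as in $x$. For Prandtl's equations, analyticity in $x$ is enough \cite{LCS}. The obstacle to a similar statement for \eqref{NS} is that the Euler equations can destroy analyticity in one Eulerian variable instantly, although they preserve it in one Lagrangian variable \cite{CKV}.

Here we determine how much regularity in $z$ is needed. The answer is any order larger than $-1$, at the scale $\sqrt\nu$. At this level there need not be a Prandtl expansion, and the Euler flow may be discontinuous, so that Kato's criterion is not available. We construct the solution by a contraction argument in coordinates adapted to the flow, and we pass to the limit in each iterate.

\subsection{Formulation in moving coordinates}

Fix $0<a<b$ and set $a_1=(a+b)/2$. Let $\chi(z)$ be smooth, equal to $1$ for $z\le a$ and to $0$ for $z\ge a_1$, and let $\theta=1-\chi$. We write vectors as $f=(f',f_d)$, and we set $(\curl f)_{ij}=\partial_if_j-\partial_jf_i$ and $L=\partial_t-\nu\Delta$.

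We look for $u$ in the form $U\circ\Phi^{-1}$, where $\Phi(t)=\mathrm{id}+\xi(t)$ is a diffeomorphism of $\Omega$. Put
$$E=D\xi=(\partial_j\xi_i)_{ij},\qquad G=(I+E)^{-1},\qquad B=\det(I+E)\,G.$$
By Piola's identity $\sum_j\partial_jB_{ji}=0$, the field $u$ is divergence-free exactly when $V=BU$ is. We define the displacement by
\begin{equation}\label{flow}
L\xi=W:=\chi\,\frac{V_d}{B_{dd}}\,e_d+\theta U,\qquad \xi|_{z=0}=0,\qquad \xi|_{t=0}=0.
\end{equation}
The last component of $B(U-W)$ vanishes, and $(U-W)'=\chi U'$. Hence
$$G(U-W)=(q,0),\qquad q:=\chi\,(I+D_x\xi')^{-1}U'.$$
The chain rule now gives $(\partial_tu+u\cdot\nabla u-\nu\Delta u)\circ\Phi=LU+N$, where
\begin{equation}\label{def-N}
N:=q\cdot\nabla_xU-\nu(G\Delta\xi)\cdot\nabla U-\nu\Big(\sum_{i,j,l}G_{ji}\partial_j(G_{li}\partial_lU)-\Delta U\Big).
\end{equation}
After multiplication by $I+E^T$, and with $\Pi=p\circ\Phi$, the system \eqref{NS} becomes
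\begin{equation}\label{NS-moving}
\begin{aligned}
LU+\nabla\Pi&=f,& f&:=-N-E^T(LU+N),\\
\dv U&=\dv R,\qquad& R&:=(I-B)U,
\end{aligned}
\end{equation}
with $U|_{z=0}=0$. The convection term contains no normal derivative, and it vanishes for $z\ge a_1$.

For $\nu=0$, these coordinates are Lagrangian far from the wall. Near the wall they are the semi-Lagrangian coordinates of Zakharov \cite{Zak}, in which the planes $\{z=\mathrm{const}\}$ label material surfaces. Analyticity along such surfaces underlies the inviscid theory of vortex sheets \cite{SSBF}, and Enciso, Fern\'andez and Meyer \cite{EFM1,EFM2} use bounded families of analytic surfaces to construct thin Euler layers. The idea of letting the coordinate map diffuse is borrowed from Constantin \cite{Con}.

\subsection{The class of initial data}

Write $g=\sum_{k\in\ZZ^{d-1}}g_k(z)e^{ik\cdot x}$. Fix $M,\rho_0>0$, $m>\frac d2+1$ and $\beta\ge0$. For $0<\nu\le1$, let $\cD_\nu$ be the set of divergence-free fields $u_0\in L^2(\Omega)$, tangent to the wall, such that
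\begin{equation}\label{H1}
\Big|\frac1{|I|}\int_Iu_{0,k}(z)\,dz\Big|\le Me^{-\rho_0|k|}\Big(1+\frac{\nu}{|I|^2}\Big)^{\beta}
\end{equation}
for all $k$ and all intervals $I\subset(0,b)$, and
\begin{equation}\label{H2}
\|u_0\|_{H^m(\{z>a\})}\le M.
\end{equation}
We impose neither the no-slip condition nor a bound on $\|u_0\|_{L^2}$.

For $\beta=0$, condition \eqref{H1} says that $u_0$ is analytic in $x$ and bounded and measurable in $z$. This case already contains the finite energy data of \cite{NN,KVW}. It also contains flat vortex sheets of variable strength, which may accumulate at the wall, and data whose vorticity is not a measure.

For $\beta>0$, condition \eqref{H1} is a bound of order $-2\beta$ in the variable $z/\sqrt\nu$. It admits layers of any thickness $\delta\le\sqrt\nu$ in which the velocity has size $(\nu/\delta^2)^\beta$. For $\beta=\frac14$ it admits every perturbation of size $\nu^{1/4}$ in the tangentially analytic $L^2$ norm. For $\beta>\frac14$ the energy of the data may tend to infinity.

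\subsection{Main results}

Let $\PP$ be the Leray projection and let $A=-\PP\Delta$ be the Stokes operator with the no-slip condition. Set $\phi_P(y)=(1+|y|^P)^{-1}$ and $\delta_t=\sqrt{\nu t}$.

\begin{theorem}\label{theo-main}
Let $0\le\beta<\frac12$. There are $T,C>0$, depending only on $d,a,b,m,\rho_0,\beta,M$, with the following property. For $0<\nu\le1$ and $u_0\in\cD_\nu$, the problem \eqref{NS} has a unique solution $u\in C([0,T];L^2)\cap L^2(0,T;H^1_0\cap L^\infty)$ with $u(0)=u_0$, and
\begin{equation}\label{bounds}
\|u(t)\|_{L^2\cap L^\infty}+\|z^{-1}u_d(t)\|_{L^\infty}+\sqrt{\nu t}\,\|\nabla u(t)\|_{L^2\cap L^\infty}\le Ct^{-\beta},\qquad 0<t\le T.
\end{equation}
Suppose in addition that $\beta=0$, $u_0\in H^1_0$, and $|\curl u_0|\le M(1+\delta^{-1}\phi_P(z/\delta))$ for some $\delta>0$ and $P>1$. Then
\begin{equation}\label{profile}
|\curl u(t,x,z)|\le C_P\Big(1+\delta_t^{-1}\phi_P(z/\delta_t)+\delta^{-1}\phi_P(z/\delta)\Big),
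\end{equation}
with $C_P$ independent of $\nu$ and $\delta$.
\end{theorem}

\begin{theorem}\label{theo-limit}
Let $0\le\beta<\frac12$, let $u_0^\nu\in\cD_\nu$ along a sequence $\nu\to0$, and let $u^\nu$ be the corresponding solutions. The following are equivalent:
\begin{itemize}
\item[(i)] $e^{-\nu tA}u_0^\nu$ converges in $L^2$ for every $t\in(0,T]$;
\item[(ii)] $u^\nu(t)$ converges in $L^2$ for every $t\in(0,T]$.
\end{itemize}
When they hold, the limit $u_0$ in (i) is independent of $t$, and the limit $u$ in (ii) is determined by $u_0$. It is a bounded weak solution of the Euler equations in $C([0,T];L^2)$, with $u(0)=u_0$ and constant energy. The convergence holds in $L^p$, $2\le p<\infty$, locally uniformly on $(0,T]$.

In particular, if $u_0^\nu\to u_0$ in $L^2$, then
\begin{equation}\label{strong}
\sup_{0\le t\le T}\|u^\nu(t)-u(t)\|_{L^2}^2+\nu\int_0^T\|\nabla u^\nu\|_{L^2}^2\,dt\longrightarrow0.
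\end{equation}
Finally, every Euler solution $v\in L^\infty(0,T';H^1\cap W^{1,\infty})$ with $T'\le T$ satisfies
\begin{equation}\label{rate}
\sup_{0\le t\le T'}\|u^\nu(t)-v(t)\|_{L^2}\le C_v\big(\|u^\nu_0-v(0)\|_{L^2}+\nu^{1/4}\big).
\end{equation}
\end{theorem}

\begin{theorem}\label{theo-sharp}
Let $d\ge2$.
\begin{itemize}
\item[(a)] For $\beta=\frac12$ there are smooth data $u_0^\nu\in\cD_\nu$, with global solutions $u^\nu$, such that $e^{-\nu tA}u_0^\nu\to0$ in $L^2$ for every $t>0$, while $\liminf_{\nu\to0}\|u^\nu(t)\|_{L^2}>0$ for all small $t>0$.
\item[(b)] Let $0\le\beta<\frac12$, and let $w:[0,\infty)\to[0,\infty)$ be nondecreasing with $\liminf_{y\to\infty}w(y)/y=0$. If $e^{-\rho_0|k|}$ is replaced by $e^{-w(|k|)}$ in \eqref{H1}, there are no $T,C$ for which \eqref{bounds} holds for all $\nu$ and all data in the class.
\end{itemize}
\end{theorem}

For $\delta=\sqrt\nu$, the bound \eqref{profile} is that of \cite[Theorem 1.1]{NN}, apart from the exponential decay as $z\to\infty$, which we neither assume nor claim. The rate in \eqref{rate} is attained by shear flows that slip at $t=0$. Weak Euler solutions with constant energy can be non-unique for vortex sheet data \cite{Sz}, so Theorem \ref{theo-limit} is also a selection principle. Part (b) of Theorem \ref{theo-sharp} concerns the bounds \eqref{bounds} only. We do not decide whether the $L^2$ inviscid limit holds for general Gevrey or Sobolev data.

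Section \ref{sec-spaces} introduces the norms. Section \ref{sec-Stokes} contains the linear estimates, and the three theorems are proved in Section \ref{sec-proof}.

\section{Analytic function spaces}\label{sec-spaces}

From now on $0<\nu\le1$, $0<T\le1$, and $0\le\beta<\frac12$ unless stated otherwise. Constants are independent of $\nu$, $k$ and $\tau$. They are also independent of $T$ until $T$ is fixed in Section \ref{sec-iteration}. Functions are defined on $\Omega$ or on $\TT^{d-1}\times\RR$, and $\nabla$ acts on the $k$th mode as $(ik,\partial_z)$.

\subsection{Analytic spaces}

Let $\zeta$ be an even Lipschitz function with $0\le\zeta\le1$, equal to $1$ for $|z|\le a_1$ and to $0$ for $|z|\ge b$. Fix $\rho>0$ with $\rho\le\rho_0/20$ and $\rho\,\mathrm{Lip}(\zeta)\le1/20$. For $0\le\tau\le T$, define the radius
$$r_\tau(z)=\rho\Big(2-(\tau/T)^{1-\beta}\Big)\zeta(z).$$
Its Lipschitz constant is at most $1/10$. Let $\cE_{k,\tau}$ be the space $L^2_z\cap L^\infty_z$ with the norm
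$$\|g\|_{k,\tau}=\|e^{|k|r_\tau}g\|_{L^2}+\|e^{|k|r_\tau}g\|_{L^\infty}.$$
For a function of time with values in a Banach space $\cE$, we use the dilation invariant H\"older norm
$$[g]_{\tau,\cE}=\sup_{0<t\le\tau}\|g(t)\|_\cE+\sup_{0<s<t\le\tau}\Big(\frac t{t-s}\Big)^{1/2}\|g(t)-g(s)\|_\cE,$$
and we abbreviate $[g]_{k,\tau}=[g]_{\tau,\cE_{k,\tau}}$. For $\gamma\in\RR$, define Banach spaces $Z_\gamma$ and $Y_\gamma$ by
$$\|f\|_{Z_\gamma}=\sum_k\sup_{0<\tau\le T}[t^\gamma f_k]_{k,\tau},\qquad
\|f\|_{Y_\gamma}=\sum_k\sup_{0<\tau\le T}\tau^{1-\beta}[t^\gamma f_k]_{k,\tau}.$$
The decreasing radius, with the supremum in time inside the sum over frequencies, follows Chemin \cite{Chemin}. A radius that vanishes away from the wall is used in \cite{KVW}.

Derivatives are recorded with their parabolic weights:
$$\cJ f=\big(f,\ t\partial_tf,\ \sqrt{\nu t}\,\nabla f,\ \nu t\nabla^2f\big).$$
By Leibniz's rule, $\cJ(fg)$ is a bilinear expression in $\cJ f$ and $\cJ g$ with constant coefficients.

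\begin{lemma}\label{lem-algebra}
For scalar functions,
\begin{gather}
\|fg\|_{Z_{\gamma+\gamma'}}\le\|f\|_{Z_\gamma}\|g\|_{Z_{\gamma'}},\qquad
\|fg\|_{Y_{\gamma+\gamma'}}\le\|f\|_{Z_\gamma}\|g\|_{Y_{\gamma'}},\label{product}\\
\|f\|_{Y_\gamma}\le T^{1-\beta}\|f\|_{Z_\gamma},\qquad
\|f\|_{Z_{\gamma+1-\beta}}\le2\|f\|_{Y_\gamma},\label{embed}\\
[t^\gamma f]_{T,\,L^2\cap L^\infty}\le CT^{\beta-1}\|f\|_{Y_\gamma}.\label{physical}
\end{gather}
In the region $|z|\le a_1$, the bound \eqref{physical} also holds with any $x$-derivative of $f$ on the left. Multiplication by a bounded function of $z$, or by $t^\kappa$ with $0\le\kappa\le1$, is bounded on $Z_\gamma$ and $Y_\gamma$.
\end{lemma}

\begin{proof}
Since $r_\tau\ge0$, we have $[gh]_{k+l,\tau}\le[g]_{k,\tau}[h]_{l,\tau}$. Summation in $k$ and $l$ gives \eqref{product}. The bound $[t^\kappa]_{\tau,\RR}\le2\tau^\kappa$ gives the second inequality in \eqref{embed} and the statement on $t^\kappa$. For \eqref{physical}, take $\tau=T$ and sum the Fourier series, noting that $r_T=\rho$ for $|z|\le a_1$. The other claims follow from the definitions.
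\end{proof}

The next lemma takes the place of the Cauchy-Kovalevskaya theorem.

\begin{lemma}\label{lem-loss}
For $0\le\gamma\le1$ and $f$ defined on $\Omega$,
$$\|\chi\nabla_xf\|_{Y_\gamma}\le CT^{1-\beta}\|\cJ f\|_{Z_\gamma}.$$
\end{lemma}

\begin{proof}
Put $h=t^\gamma\chi f$ and $g=\partial_t(th)$. Then $\|g\|_{Z_0}\le C\|\cJ f\|_{Z_\gamma}$ and $h(t)=\int_0^1g(\lambda t)\,d\lambda$. On the support of $g$, for $s\le\tau$, concavity gives
$$r_s-r_\tau\ge c_\tau(\tau-s),\qquad c_\tau=\tfrac12\rho T^{\beta-1}\tau^{-\beta}.$$
By dilation invariance, for $k\neq0$,
$$[h_k]_{k,\tau}\le\frac1\tau\int_0^\tau[g_k]_{s,\cE_{k,\tau}}\,ds
\le\frac1\tau\int_0^\tau e^{-c_\tau|k|(\tau-s)}[g_k]_{k,s}\,ds
\le\frac{2T^{1-\beta}}{\rho|k|\tau^{1-\beta}}\sup_{s\le T}\,[g_k]_{k,s}.$$
Multiply by $|k|\tau^{1-\beta}$ and sum over $k$.
\end{proof}

\subsection{Elliptic estimates}

\begin{lemma}\label{lem-elliptic}
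Let $\ell>0$ and $\ell\ge|k|/5$. Convolution with $\ell e^{-\ell|z|}$ has norm at most $4$ for each of the norms $\|e^{|k|r_\tau}\cdot\|_{L^p}$. The operators $\partial_i\partial_j\Delta^{-1}$ on $\TT^{d-1}\times\RR$, and $\PP$ on $\Omega$, are uniformly bounded on $\cE_{k,\tau}$. Moreover,
\begin{equation}\label{interp}
[\sqrt{\nu t}\,\nabla g]_{k,\tau}\le C[g]_{k,\tau}+C[\nu t\nabla^2g]_{k,\tau}.
\end{equation}
\end{lemma}

\begin{proof}
The first claim follows from Young's inequality and $|k||r_\tau(z)-r_\tau(y)|\le\ell|z-y|/2$. For $k\ne0$, the operator $\partial_i\partial_j\Delta^{-1}$ is $\delta_{id}\delta_{jd}$ times the identity plus a convolution whose kernel is bounded by $|k|e^{-|k||z|}$. For $k=0$ only the first term is present. The projection $\PP$ is obtained by extending $f'$ evenly and $f_d$ oddly, applying $I-\nabla\Delta^{-1}\dv$, and restricting to $z>0$.

For \eqref{interp}, we first show that for every $\ell>0$,
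$$\ell\|\nabla h\|_{k,\tau}\le C\|h\|_{k,\tau}+C\ell^2\|\nabla^2h\|_{k,\tau}.$$
If $\ell|k|\ge1$, the left side is at most $\ell^2|k|\|\nabla h\|_{k,\tau}$. If $\ell|k|\le1$, the weight varies by a bounded factor over a distance $\ell$, and we use
$$\ell h'(z)=h(z+\ell)-h(z)-\int_0^\ell(\ell-y)h''(z+y)\,dy.$$
Now take $\ell=\sqrt{\nu t}$, with $h=g(t)$ and with $h=g(t)-g(s)$ for $t/2\le s<t$.
\end{proof}

\section{The Stokes problem}\label{sec-Stokes}

This section concerns the linear system
\begin{equation}\label{Stokes}
LU+\nabla\Pi=f,\qquad\dv U=\dv R,\qquad U|_{z=0}=0,\qquad U|_{t=0}=u_0,
\end{equation}
where $f$ and $R$ are given and $R$ vanishes on the wall. Introduce the Duhamel operators
$$\cS f=\int_0^te^{-\nu(t-s)A}\PP f(s)\,ds,\qquad \cH f=\int_0^te^{\nu(t-s)\Delta}f(s)\,ds,$$
the second one acting on $\TT^{d-1}\times\RR$. We solve \eqref{Stokes} by
\begin{equation}\label{def-V}
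U=V+R,\qquad V=e^{-\nu tA}u_0+\cS(f-LR),
\end{equation}
and we measure the solution in the norm
$$\|U\|_X=\|\cJ U\|_{Z_\beta}+\|\cJ(\theta\nabla U)\|_{Z_\beta}.$$

\begin{proposition}\label{prop-Stokes}
Let $u_0\in\cD_\nu$, and suppose that
$$\|(f,R)\|_F:=\|f\|_{Y_{2\beta}}+\|\theta\curl f\|_{Y_{2\beta}}+\|\cJ R\|_{Y_{2\beta-1}}+\|\cJ(\theta\dv R)\|_{Z_\beta}$$
is finite. Then \eqref{def-V} defines a solution $U\in C([0,T];L^2)$ of \eqref{Stokes}, and
$$\|U\|_X+\|\cJ V\|_{Z_\beta}+\|\cJ(U-e^{-\nu tA}u_0)\|_{Y_{2\beta-1}}\le C_0\big(M+\|(f,R)\|_F\big).$$
If $u_0=0$, the term $M$ can be omitted.
\end{proposition}

\subsection{The resolvent}

We work with explicit formulas, as in \cite{DHP}. For $\mu\ne0$ with $|\arg\mu|\le3\pi/4$, set $\sigma=\sqrt{\mu+|k|^2}$. Then
$$|\sigma|^2\ge2^{-1/2}\max(|\mu|,|k|^2),\qquad \Re\sigma\ge|\sigma|/3\ge|k|/5.$$

\begin{lemma}\label{lem-resolvent}
Let $f=\PP f$ consist of the single mode $k$, and let $V=(\mu+A)^{-1}f$. Then
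\begin{equation}\label{resolvent}
\sum_{j=0}^2|\sigma|^{2-j}\|\partial_z^jV\|_{k,\tau}\le C\|f\|_{k,\tau}.
\end{equation}
The same bound holds for $(\mu-\Delta)^{-1}$ on the whole line. If $|\mu|\ge1$, then also $\|V\|_{k,\tau}\le C\|v\|_{k,\tau}$, where $v=(2\sigma)^{-1}e^{-\sigma|\cdot|}*f$, with $f'$ extended evenly and $f_d$ oddly.
\end{lemma}

\begin{proof}
The function $v=(\mu-\Delta)^{-1}f$ satisfies \eqref{resolvent} by Lemma \ref{lem-elliptic}. It is divergence-free, and $v_d(0)=0$. Let $h\in\mathbb C^{d-1}$ be the tangential part of $v(0)$, and write $r=r_\tau$. By H\"older's inequality,
\begin{equation}\label{trace}
e^{|k|r(0)}|h|\le C|\sigma|^{-2+1/p}\|e^{|k|r}f\|_{L^p},\qquad p=2,\infty.
\end{equation}
Define
$$\psi(z)=\int_0^ze^{-|k|(z-y)}e^{-\sigma y}\,dy,\qquad
v^c=\Big(he^{-\sigma z}-\frac{k}{|k|}(k\cdot h)\psi,\ -i(k\cdot h)\psi\Big),$$
omitting the terms with $\psi$ if $k=0$. Since $\partial_z\psi=e^{-\sigma z}-|k|\psi$, the field $v^c$ is divergence-free, and $v^c(0)=v(0)$. Since $(\sigma^2-\partial_z^2)\psi=(\sigma+|k|)e^{-|k|z}$, the field $(\mu-\Delta)v^c$ is a multiple of $\nabla e^{-|k|z}$. Hence $V=v-v^c$.

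Lemma \ref{lem-elliptic} and the formula for $\partial_z\psi$ give
$$\|e^{|k|r}\partial_z^jv^c\|_{L^p}\le Ce^{|k|r(0)}|h|\,|\sigma|^{j-1/p},\qquad j=0,1,2.$$
Together with \eqref{trace}, this proves \eqref{resolvent}. For the last claim, use $e^{|k|r(0)}|h|\le\|v\|_{k,\tau}$ in place of \eqref{trace}.
\end{proof}

Let $\cA$ denote either $\nu A$ or $-\nu\Delta$. The contour integral for the semigroup, and the limit $\mu\to0$ in \eqref{resolvent}, yield
\begin{equation}\label{semigroup}
\|(t\cA)^je^{-t\cA}g\|_{k,\tau}\le C_j\|g\|_{k,\tau}\quad(j\ge0),\qquad \nu\|\nabla^2g\|_{k,\tau}\le C\|\cA g\|_{k,\tau}.
\end{equation}
In the second inequality, $g\in\cE_{k,\tau}$ lies in the domain of $\cA$. Both inequalities also hold in the unweighted $L^2$ norm, by taking $r=0$ and $p=2$.

\subsection{Duhamel estimates}

The following is the classical maximal regularity in weighted H\"older spaces; see \cite[Chapter 4]{Lunardi}. We include the proof to show that the constants are uniform.

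\begin{lemma}\label{lem-Duhamel}
For $0\le\gamma<1$,
$$\|\cJ\cS f\|_{Z_{\gamma-1}}\le C\|f\|_{Z_\gamma},\qquad\|\cJ\cS f\|_{Y_{\gamma-1}}\le C\|f\|_{Y_\gamma},$$
and the same holds for $\cH$.
\end{lemma}

\begin{proof}
Fix $k$ and $\tau$, put $\cE=\cE_{k,\tau}$, and let $v=\int_0^te^{-(t-s)\cA}f(s)\,ds$. By \eqref{semigroup} and Lemma \ref{lem-elliptic}, it is enough to show that
$$[t^{\gamma-1}v]_{\tau,\cE}+[t^\gamma\partial_tv]_{\tau,\cE}+[t^\gamma\cA v]_{\tau,\cE}\le C[t^\gamma f]_{\tau,\cE}.$$
The norm $[t^\gamma g]_{\tau,\cE}$ is equivalent to $\sup_{t_0\le\tau}t_0^\gamma\|g(t_0\,\cdot)\|_{C^{1/2}([1/2,1];\cE)}$, and the first bound in \eqref{semigroup} is unchanged when $\cA$ is replaced by $t_0\cA$. We may therefore assume $[t^\gamma f]_{1,\cE}\le1$ and estimate in $C^{1/2}([\frac12,1];\cE)$. Since $v$ is bounded and $\partial_tv=f-\cA v$, only $\cA v$ needs attention.

The function $(f-f(\frac14))\mathbf 1_{t<1/4}$ is bounded in $L^1(0,1;\cE)$. Its contribution to $\cA v$ is therefore Lipschitz on $[\frac12,1]$. After removing it, $f$ is bounded in $C^{1/2}([0,1];\cE)$. We have
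\begin{equation}\label{Av}
\cA v(t)=Q(t)+(I-e^{-t\cA})f(t),\qquad Q(t)=\int_0^t\cA e^{-(t-s)\cA}\big(f(s)-f(t)\big)\,ds.
\end{equation}
The second term is bounded in $C^{1/2}([\frac12,1];\cE)$, and $Q$ is bounded. For $t=t_1+h$ with $h>0$,
\begin{align*}
Q(t)-Q(t_1)={}&\int_0^{t_1}\cA\big(e^{-(t-s)\cA}-e^{-(t_1-s)\cA}\big)\big(f(s)-f(t_1)\big)\,ds\\
&+(e^{-h\cA}-e^{-t\cA})\big(f(t_1)-f(t)\big)+\int_{t_1}^t\cA e^{-(t-s)\cA}\big(f(s)-f(t)\big)\,ds.
\end{align*}
The first integral is at most $C\int_0^\infty hy^{-1/2}(y+h)^{-1}dy=C\pi h^{1/2}$. The other two terms are also $O(h^{1/2})$.
\end{proof}

\subsection{The initial data}

This is the only place where \eqref{H1} is used.

\begin{lemma}\label{lem-data}
For $u_0\in\cD_\nu$,
$$\|\cJ e^{-\nu tA}u_0\|_{Z_\beta}+\|\cJ e^{\nu t\Delta}(\theta\curl u_0)\|_{Z_\beta}\le CM.$$
\end{lemma}

\begin{proof}
On $(a,b)$, the primitive $\int_a^zu_{0,k}$ is bounded by $CMe^{-\rho_0|k|}$, and its $H^3$ norm is at most $CM$. Interpolation gives $\|u_{0,k}\|_{W^{1,\infty}(a,b)}\le CMe^{-\rho_0|k|/6}$. For $z>b$ the weight equals $1$, and $\sum_k\|g_k\|_{L^2\cap L^\infty}\le C\|g\|_{H^{m-1}}$ because $m-1>d/2$. As $r_0\le\rho_0/10$, the numbers
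$$M_k=Me^{-\rho_0|k|/2}+\|\mathbf 1_{z>a}u_{0,k}\|_{k,0}+\|\mathbf 1_{z>a}\nabla u_{0,k}\|_{k,0}$$
satisfy $\sum_kM_k\le CM$.

Let $|\mu|\ge1$, and let $h=\mathbf 1_{(0,a)}u_{0,k}$. The function $\ell\mapsto\ell(1+\nu/\ell^2)^\beta$ is increasing, so $h$ satisfies \eqref{H1} for all intervals of $\RR$. From the identity
$$\frac1{2\sigma}\big(e^{-\sigma|\cdot|}*h\big)(z)=\frac12\int_0^\infty e^{-\sigma\ell}\Big(\int_{z-\ell}^{z+\ell}h\Big)\,d\ell$$
we see that this convolution is bounded by
$$CMe^{-\rho_0|k|}\,|\sigma|^{-2}(1+\nu|\sigma|^2)^\beta\,e^{-c\,\mathrm{dist}(z,(0,a))}.$$
The reflection of $h$ is treated in the same way, and the part of $u_{0,k}$ in $z>a$ by Lemma \ref{lem-elliptic}. The function $y\mapsto y^{-1}(1+\nu y)^\beta$ is decreasing, so the last claim of Lemma \ref{lem-resolvent} gives
$$\|(\mu+A)^{-1}u_{0,k}\|_{k,0}\le CM_k|\mu|^{-1}(1+\nu|\mu|)^\beta.$$
Integrate against $e^{\nu t\mu}$ along the boundary of $\{|\arg\mu|\le3\pi/4,\ |\mu|\ge1/(\nu t)\}$. This yields $\|e^{-\nu tA}u_{0,k}\|_{k,0}\le CM_kt^{-\beta}$. Applying this at time $t/2$ and then \eqref{semigroup}, we get
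$$\|(\nu tA)^je^{-\nu tA}u_{0,k}\|_{k,0}\le CM_kt^{-\beta},\qquad j=0,1,2.$$
The heat flow of $\theta\curl u_0$ obeys the same bounds, directly by \eqref{semigroup}. Since $[g]_{k,\tau}\le C\sup_t(\|g\|_{k,0}+\|t\partial_tg\|_{k,0})$, the lemma follows from \eqref{semigroup} and \eqref{interp}.
\end{proof}

\subsection{Proof of Proposition \ref{prop-Stokes}}

We have $\|LR\|_{Y_{2\beta}}\le C\|\cJ R\|_{Y_{2\beta-1}}$, and $Y_{2\beta-1}\subset Z_\beta$ by \eqref{embed}. We apply Lemma \ref{lem-Duhamel} with $\gamma=2\beta$, which is where $\beta<\frac12$ is needed. Together with Lemma \ref{lem-data}, it gives all the stated bounds except the one on $\theta\nabla U$. Continuity at $t=0$ follows from \eqref{physical}.

Extend $\theta\curl U$ by zero to $z<0$. Taking the curl of \eqref{Stokes}, we find
$$L(\theta\curl U)=\theta\curl f-2\nu\theta'\partial_z\curl U-\nu\theta''\curl U=\theta\curl f+\nu\sum_{|j|\le2}\partial^j(c_jU),$$
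with smooth coefficients $c_j(z)$ supported in $[a,a_1]$. As $\theta\curl U\in C([0,T];H^{-1})$, Duhamel's formula applies:
\begin{equation}\label{curl}
\theta\curl U=e^{\nu t\Delta}(\theta\curl u_0)+\cH(\theta\curl f)+\varpi,\qquad\varpi:=\nu\sum_{|j|\le2}\partial^j\cH(c_jU).
\end{equation}
Lemmas \ref{lem-Duhamel} and \ref{lem-data} bound $\cJ$ of the first two terms in $Z_\beta$. Lemma \ref{lem-Duhamel} also gives $\|\varpi\|_{Z_\beta}\le C\|U\|_{Z_\beta}$. Next,
\begin{equation}\label{tvarpi}
t\varpi=\cH\Big(\varpi+\nu t\sum_{|j|\le2}\partial^j(c_jU)\Big),\qquad \cJ\varpi=t^{-1}\cJ(t\varpi)-(0,\varpi,0,0).
\end{equation}
A second application of that lemma therefore gives $\|\cJ\varpi\|_{Z_\beta}\le C\|\cJ U\|_{Z_\beta}$.

Let $g=\theta U$. We now control $\cJ\curl g$ in $Z_\beta$, and also $\cJ\dv g$, because $\dv g=\theta\dv R+\theta'U_d$. The identity
\begin{equation}\label{divcurl}
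\partial_lg_j=\partial_l\partial_j\Delta^{-1}\dv g+\sum_i\partial_l\partial_i\Delta^{-1}(\curl g)_{ij}
\end{equation}
commutes with $\cJ$. Lemma \ref{lem-elliptic} then bounds $\cJ\nabla g$, and hence $\cJ(\theta\nabla U)$, in $Z_\beta$. \qed

\section{Proof of the main theorems}\label{sec-proof}

\subsection{Nonlinear iteration}\label{sec-iteration}

Set $\varepsilon=T^{(1-\beta)/2}$ and $\|\xi\|_{X'}=\|\cJ\xi\|_{Y_{\beta-1}}+\|\cJ E\|_{Y_{\beta-1}}$. Consider the real pairs $(U,\xi)$ that vanish on the wall and satisfy
\begin{equation}\label{ball}
\|U\|_X\le2C_0M,\qquad\|\xi\|_{X'}\le\varepsilon.
\end{equation}
They form a complete metric space for the norm $\|U\|_X+\varepsilon^{-1}\|\xi\|_{X'}$.

Given such a pair, define $f$ and $R$ by \eqref{def-N}--\eqref{NS-moving}, and let $\tilde U,\tilde V$ be given by \eqref{def-V}. The field
$$W=\chi B_{dd}^{-1}\tilde V_d\,e_d+\theta U$$
vanishes on the wall. We extend it oddly in $z$ and put $\tilde\xi=\cH W$. We claim that $(U,\xi)\mapsto(\tilde U,\tilde\xi)$ is a contraction when $T$ is small.

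By \eqref{embed}, $\|\cJ E\|_{Z_0}\le2\varepsilon$. Call a \emph{coefficient} any product of fixed bounded functions of $z$, powers of $\sqrt{\nu t}$, components of $\cJ E$, and fixed functions of $E$ that are analytic near $0$. For small $\varepsilon$, Lemma \ref{lem-algebra} shows that coefficients act boundedly on every $Z_\gamma$ and $Y_\gamma$, with Lipschitz dependence on $\cJ E\in Z_0$. We write $\la g\ra$ for a finite sum of components of $g$ multiplied by coefficients, and we set $\cU=(\cJ U,\cJ(\theta\nabla U))$.

By Lemmas \ref{lem-algebra} and \ref{lem-loss}, the following factors are small:
\begin{equation}\label{small}
\begin{gathered}
\|t^{-1}\cJ E\|_{Y_\beta}\le\varepsilon,\qquad\|\chi\nabla_xE\|_{Y_0}\le C\varepsilon^2,\\
\|\cU\|_{Y_\beta}+\|\chi\nabla_xU\|_{Y_\beta}+\|\chi\nabla_x(\theta\nabla U)\|_{Y_\beta}\le C\varepsilon^2.
\end{gathered}
\end{equation}

\medskip
\noindent\emph{The sources.} The viscous terms in \eqref{def-N} have the form $\nu c(E)E\,\nabla^2U$ or $\nu c(E)\nabla E\,\nabla U$, with $c$ analytic. Hence
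$$N=\la\cU\,\chi\nabla_xU\ra+\la t^{-1}\cJ E\;\cU\ra.$$
Commuting $\theta$ with the derivatives shows that $\sqrt{\nu t}\,\theta\nabla^2U$, $\nu t\,\theta\nabla^3U$, $tLU$ and $t\theta\nabla LU$ are all of the form $\la\cU\ra$. The matrix in $q$ depends only on $D_x\xi$, whose gradient consists of components of $\nabla_xE$. Therefore
$$\theta\nabla N=\la\cU\,\cU\ra+\la\cU\,\cU\,\chi\nabla_xE\ra+\la\cU\,\chi\nabla_xU\ra+\la\cU\,\chi\nabla_x(\theta\nabla U)\ra+\la t^{-1}\cJ E\;\cU\ra.$$
By \eqref{product} and \eqref{small}, $N$ and $\theta\nabla N$ are $O(\varepsilon)$ in $Y_{2\beta}$. For $\Lambda=LU+N$, we have
$$\curl(E^T\Lambda)_{ij}=\sum_l\big(\partial_j\xi_l\,\partial_i\Lambda_l-\partial_i\xi_l\,\partial_j\Lambda_l\big).$$
It follows that
$$f=\la N\ra+\la t^{-1}E\,\cU\ra,\qquad\theta\curl f=\la\theta\nabla N\ra+\la t^{-1}E\,\cU\ra.$$
Piola's identity gives $\dv R=\sum_{i,j}(\delta_{ji}-B_{ji})\partial_jU_i$. Thus $\cJ R$ and $\cJ(\theta\dv R)$ are of the form $\la\cJ E\;\cU\ra$, which is $O(\varepsilon)$ in $Y_{2\beta-1}\subset Z_\beta$. Altogether $\|(f,R)\|_F\le C\varepsilon$, and Proposition \ref{prop-Stokes} gives
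$$\|\tilde U\|_X+\|\cJ\tilde V\|_{Z_\beta}\le C_0M+C\varepsilon.$$

\medskip
\noindent\emph{The displacement.} The entries $B_{dj}$ are minors of the first $d-1$ columns of $I+E$, so they depend only on $D_x\xi$. Moreover $\partial_z\tilde V_d=-\dv_x\tilde V'$. Both $W$ and $\nabla W$ are therefore of the form
$$\la\cU\ra+\la\tilde V\ra+\la\chi\nabla_x\tilde V\ra+\la\tilde V\,\chi\nabla_xE\ra,$$
and they are $O(\varepsilon^2)$ in $Y_\beta$. The odd extension creates no jump at $z=0$. Lemma \ref{lem-Duhamel} now gives $\|\tilde\xi\|_{X'}\le C\varepsilon^2$.

\medskip
For small $\varepsilon$, the set \eqref{ball} is thus invariant. Every expression above is a sum of products. Taking differences one factor at a time shows that the map has Lipschitz constant at most $C\varepsilon$. We fix $T$ so that this constant is at most $\frac12$, and obtain a fixed point. At the fixed point $\tilde V=U-R=BU$, so \eqref{flow} and \eqref{NS-moving} hold. By \eqref{physical},
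\begin{equation}\label{near0}
\|U(t)-e^{-\nu tA}u_0\|_{L^2\cap L^\infty}\le Ct^{1-2\beta},\qquad|\xi|+|E|+t|\partial_t\xi|\le Ct^{1-\beta}.
\end{equation}

We may also assume $|E|\le\frac12$. Then $\Phi(t)$ is a $W^{3,\infty}$ perturbation of the identity and a diffeomorphism of $\Omega$, with $z/2\le\Phi_d\le3z/2$. Hence $u=U\circ\Phi^{-1}$ is a strong solution of \eqref{NS} for $t>0$. We shall use the following fact, which is proved by approximating $g$ with continuous functions of compact support:
\begin{equation}\label{composition}
g^n\circ\Psi^n\to g\circ\Psi\quad\text{in }L^2
\end{equation}
whenever $g^n\to g$ in $L^2$ and the homeomorphisms $\Psi^n$ of $\Omega$ are uniformly bi-Lipschitz and converge locally uniformly to $\Psi$. It shows that $u\in C([0,T];L^2)$ and $u(0)=u_0$. The energy equality then gives $u\in L^2(0,T;H^1_0)$.

The bounds on $u$ and $\nabla u$ in \eqref{bounds} follow from \eqref{ball} and \eqref{physical}. The bound on $u_d/z$ needs a proof only for $z\le a$. There $\nabla_xE$ and $t^\beta\nabla_xV$ are bounded, so integration from the wall gives $|D_x\xi|\le Cz$ and $|V_d|\le Czt^{-\beta}$. For $j<d$ we have $|B_{dj}|\le C|D_x\xi|$. Since $V_d=\sum_jB_{dj}U_j$, we obtain $|U_d|\le Czt^{-\beta}$, as required.

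Finally, the difference $\bar u$ of two solutions satisfies $\frac d{dt}\|\bar u\|_{L^2}^2\le\nu^{-1}\|u\|_{L^\infty}^2\|\bar u\|_{L^2}^2$. This gives uniqueness, because $2\beta<1$.

\subsection{Propagation of boundary layers}

We now prove \eqref{profile}, so that $\beta=0$ and $u_0\in H_0^1$. Since $u\cdot\nabla u\in L^2((0,T)\times\Omega)$, the $L^2$ theory of the Stokes system gives $u\in C([0,T];H^1)\cap L^2(0,T;H^2)$. Let $\omega=\curl u$.

The derivative $\nabla_xU$ is bounded: by analyticity for $z\le a_1$, and because $\theta=1$ for $z\ge a_1$. Hence
$$Du\circ\Phi=\partial_zU\otimes n+O(1),\qquad n=G^Te_d,\qquad \tfrac23\le|n|\le2.$$
Taking the trace gives $\partial_zU\cdot n=O(1)$. Taking the antisymmetric part then gives $|\partial_zU|\le C(1+|\omega|)$. Consequently $|(Du)^2|\le C(1+|\omega|)$. The source in the vorticity equation is a multiple of the antisymmetric part of $(Du)^2$. For a suitable constant $K$ we therefore have
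$$(L+u\cdot\nabla)|\omega|\le\tfrac K2(1+|\omega|),\qquad|u_d|\le Kz,\qquad|\omega|\le K/\delta_t.$$

Let $\Gamma_s$ be the heat kernel on $\RR$, let $s(t)=\nu\int_0^te^{-2Kt'}dt'$, and let $g=1+M+M\delta^{-1}\phi_P(\cdot/\delta)$. Define the barrier
$$\Psi(t,z)=e^{Kt}\big(\Gamma_{s(t)}*g+4K\,\Gamma_{s(t)}\big)(e^{-Kt}z).$$
It satisfies $\Psi\ge1$ and $\partial_z\Psi\le0$ for $z\ge0$, and $\Psi(t,0)\ge K/\delta_t$. Moreover
$$(L+u\cdot\nabla)\Psi=K\Psi+(u_d-Kz)\partial_z\Psi\ge\tfrac K2(1+\Psi).$$
The function $(|\omega|-\Psi)_+$ vanishes on the wall and tends to $0$ in $L^2$ as $t\to0$. The energy estimate and Gronwall's lemma show that it vanishes identically. Splitting the convolution at $|y|=z/2$ gives
$$\Gamma_s*g(z)\le g(z/2)+C_P\Gamma_s(z/2).$$
Since $s(t)$ is comparable to $\nu t$, we obtain \eqref{profile}. This completes the proof of Theorem \ref{theo-main}.

\subsection{The inviscid limit}

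We turn to Theorem \ref{theo-limit}. Say that a sequence $g^\nu$, bounded in one of the spaces $Z_\gamma$ or $Y_\gamma$, is \emph{convergent} if $g^\nu(t)$ converges in $L^2$ for each $t\in(0,T]$. At a fixed time such a sequence is bounded in $L^\infty$, and all $x$-derivatives of $\chi g^\nu$ are bounded in $L^2$. Convergence is therefore preserved by products, by $\chi\nabla_x$, and by multiplication by coefficients when $\cJ E^\nu$ is convergent. It is also preserved by $\PP$ and $\partial_i\partial_j\Delta^{-1}$.

\begin{lemma}\label{lem-conv}
If $f^\nu$ is convergent and bounded in $Y_\gamma$, with $0\le\gamma<1$, then $\cJ\cS f^\nu$ and $\cJ\cH f^\nu$ are convergent.
\end{lemma}

\begin{proof}
Let $v^\nu$ be the Duhamel integral; in the Stokes case we may assume $f^\nu=\PP f^\nu$. By the spectral theorem, $e^{-t\cA}\to I$ and $t\cA e^{-t\cA}\to0$ strongly in $L^2$ as $\nu\to0$, and both operators have norm at most $1$. Thus $v^\nu(t)$ converges by dominated convergence. By \eqref{physical}, the integrand in \eqref{Av} is bounded in $L^2$ by $C_ts^{-\gamma}(t-s)^{-1/2}$. Hence $\cA v^\nu(t)\to0$. It follows that $\partial_tv^\nu(t)$ converges and that $\nu\nabla^2v^\nu(t)\to0$. Finally $\sqrt\nu\,\nabla v^\nu(t)\to0$ by interpolation.
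\end{proof}

\noindent\emph{(i) implies (ii).} Put $U^\nu_*=e^{-\nu tA}u_0^\nu$. Writing $U_*^\nu(t)=e^{-\nu(t-s)A}U_*^\nu(s)$, we see that its limit $u_0$ is independent of $t$ and that $\cJ U^\nu_*$ is convergent.

We next check that $g^\nu=\theta\curl u_0^\nu$ converges in $L^2$. Formula \eqref{curl} with $f=R=0$, together with Lemma \ref{lem-conv}, shows that $e^{\nu T\Delta}g^\nu$ converges in $H^{-1}$. By \eqref{H2}, $g^\nu$ is bounded in $H^1$. Hence $e^{\nu T\Delta}g^\nu$ converges in $L^2$, and it differs from $g^\nu$ by $O(\sqrt\nu)$. In particular $\cJ e^{\nu t\Delta}g^\nu$ is convergent.

Start the iteration of Section \ref{sec-iteration} from $(0,0)$. Suppose that $\cU$, $\cJ\xi$ and $\cJ E$ are convergent for one iterate. The formulas of that section show that $f$, $\theta\curl f$, $\cJ R$ and $\cJ(\theta\dv R)$ are convergent. By Lemma \ref{lem-conv}, so are $\cJ\tilde V$ and $\cJ\tilde U$. By \eqref{curl}--\eqref{divcurl} and the same lemma, so is $\cJ(\theta\nabla\tilde U)$. Then $W$ and $\nabla W$ are convergent, and hence so are $\cJ\tilde\xi$ and $\cJ D\tilde\xi$.

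By induction every iterate is convergent. The $j$th iterate lies within $C2^{-j}$ of the fixed point, uniformly in $\nu$. Therefore $\cJ U^\nu$ and $\cJ\xi^\nu$ are convergent for the fixed points themselves.

Let $U$ and $\xi$ be the limits of $U^\nu$ and $\xi^\nu$. The bound on $t\partial_tU^\nu$ shows that $U^\nu\to U$ in $L^2$, locally uniformly on $(0,T]$. By \eqref{near0}, the $\xi^\nu$ are equicontinuous in $(t,x,z)$, so $\xi^\nu\to\xi$ uniformly. The inverse maps $(\Phi^\nu)^{-1}$ then converge uniformly too. By \eqref{composition}, $u^\nu\to u:=U\circ\Phi^{-1}$ in $L^2$, locally uniformly on $(0,T]$. Convergence in $L^p$ follows from \eqref{bounds}.

\medskip
\noindent\emph{Properties of the limit.} Lemma \ref{lem-data} at $t=T$ shows that $u_0$ is bounded, and \eqref{near0} gives $\|U(t)-u_0\|_{L^2\cap L^\infty}\le Ct^{1-2\beta}$. Thus $u$ is bounded, belongs to $C([0,T];L^2)$, and satisfies $u(0)=u_0$. As a strong limit, it is a weak solution of the Euler equations. Two sequences with the same $u_0$ can be merged into one sequence satisfying (i), so $u$ depends only on $u_0$.

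The sequence $\sqrt\nu\,\nabla U^\nu(t)$ converges in $L^2$, and it tends to $0$ in distributions. By \eqref{bounds} and dominated convergence, $\nu\int_s^T\|\nabla u^\nu\|_{L^2}^2\,dt\to0$ for each $s>0$. The energy equality shows that $\|u(t)\|_{L^2}$ is constant on $(0,T]$, and by continuity on $[0,T]$.

If $u_0^\nu\to u_0$ in $L^2$, then $U^\nu_*\to u_0$ in $C([0,T];L^2)$. By \eqref{near0}, the convergence of $U^\nu$, and hence that of $u^\nu$, is uniform on $[0,T]$. The energy equality then gives \eqref{strong}.

\medskip
\noindent\emph{(ii) implies (i).} By \eqref{near0}, every subsequence has a further subsequence along which $\Phi^\nu$ converges locally uniformly on $[0,T]\times\overline\Omega$. Along it, \eqref{composition} shows that $U^\nu(s)=u^\nu(s)\circ\Phi^\nu(s)$ has a limit $U(s)$ in $L^2$ for every $s>0$. For $0<s<t$, \eqref{near0} gives
$$\|U^\nu_*(t)-e^{-\nu(t-s)A}U^\nu(s)\|_{L^2}\le Cs^{1-2\beta}.$$
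Hence $\limsup\|U_*^\nu(t)-U(s)\|_{L^2}\le Cs^{1-2\beta}$. Letting $s\to0$, we see that $U_*^\nu(t)$ is a Cauchy sequence. By the first part of the proof, its limit equals $\lim_{s\to0}\lim_{\nu\to0}u^\nu(s)$, which does not depend on the subsequence. This proves (i).

\medskip
\noindent\emph{The rate.} For $t>0$, the difference $\bar u=u^\nu-v$ satisfies
$$\frac12\frac d{dt}\|\bar u\|_{L^2}^2+\nu\|\nabla u^\nu\|_{L^2}^2=-\int_\Omega(\bar u\cdot\nabla v)\cdot\bar u+\nu\int_\Omega\nabla u^\nu:\nabla v+\nu\int_{z=0}\partial_zu^\nu\cdot v.$$
By \eqref{bounds}, the boundary term is at most $C_v\sqrt\nu\,t^{-1/2-\beta}$, which is integrable in time. Young's inequality and Gronwall's lemma give \eqref{rate}. Only \eqref{bounds} was used in this last step. Theorem \ref{theo-limit} is proved.

\subsection{Sharpness of the hypotheses}

Planar flows are solutions in every dimension, so we take $d=2$. We write $\nabla^\perp=(-\partial_z,\partial_x)$.

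\begin{proof}[Proof of Theorem \ref{theo-sharp}(a)]
The mechanism is the transfer from high to low frequencies used by Bourgain and Pavlovi\'c \cite{BP}. Let $\phi=g(z)\cos x$ with $0\ne g\in C_c^\infty((0,a))$, and for $0<\delta<1$ set
$$u_0^\delta=\sqrt\nu\,\nabla^\perp\big(\phi\cos(z/\delta)\big),\qquad h^\delta=e^{-\nu t/\delta^2}u_0^\delta.$$
The integral of $u_0^\delta$ in $z$ over any interval is at most $C\sqrt\nu\,\|g\|_{L^\infty}$. So $u_0^\delta\in\cD_\nu$ with $\beta=\frac12$, provided $g$ is small. Let $u^\delta$ be the global solution with this datum.

We first fix $\nu$ and let $\delta\to0$. The horizontal component of $u_0^\delta$ is $O(\delta^{-1})$, and the vertical one is $O(1)$. Consequently
$$|\nabla h^\delta|+|h^\delta\cdot\nabla h^\delta|+|Lh^\delta|\le C\delta^{-2}e^{-\nu t/\delta^2}.$$
The time integral of the right side is independent of $\delta$. The energy estimate therefore bounds $u^\delta-h^\delta$ in $L^\infty(0,1;L^2)\cap L^2(0,1;H_0^1)$, uniformly in $\delta$. By the Aubin-Lions lemma, applied away from $t=0$, a subsequence converges in $L^2(0,1;L^2_{\rm loc})$ to a field $\bar u^\nu$ in the same space.

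Also $u_0^\delta\to0$ in distributions, $h^\delta\to0$ in $L^1(0,1;L^2)$, and $h^\delta\otimes h^\delta$ converges weakly to $\frac14\phi^2e_1\otimes e_1$ times the Dirac mass at $t=0$. We pass to the limit in the weak formulation. It shows that $\bar u^\nu$ is the unique Leray solution with datum
$$\bar u_0=-\tfrac14\PP\big(\partial_x(\phi^2)\,e_1\big).$$
By weak equicontinuity in time, $u^\delta(t)\rightharpoonup\bar u^\nu(t)$ for each $t>0$.

The field $\bar u_0$ is nonzero, since $\partial_x(\phi^2)e_1$ is not a gradient. It is smooth, decays exponentially, and has only the modes $k=\pm2$. Theorem \ref{theo-limit} with $\beta=0$ thus provides $t_1>0$ such that $\|\bar u^\nu(t_1)\|_{L^2}\to\|\bar u_0\|_{L^2}$ as $\nu\to0$.

Two integrations by parts give $|\int u_0^\delta\cdot\varphi|\le C\delta\|\varphi\|_{H^2}$. We can therefore choose $\delta=\delta(\nu)$ so small that
$$\|e^{-\nu^2A}u_0^\delta\|_{L^2}\le\nu,\qquad\|u^\delta(t_1)\|_{L^2}\ge\|\bar u^\nu(t_1)\|_{L^2}-\nu.$$
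The energies of both flows are nonincreasing. Hence the Stokes flows tend to zero for every $t>0$, while $\liminf_{\nu\to0}\|u^{\delta(\nu)}(t)\|_{L^2}\ge\|\bar u_0\|_{L^2}$ for $t\le t_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo-sharp}(b)]
Following Grenier \cite{Grenier}, we rescale an unstable shear flow $g(z)e_1$, with $g$ supported in $[0,2]$.

\emph{An unstable profile.} The stream function $(g-c)F(z)e^{i(x-ct)}$, with $\Im c>0$, solves the linearized Euler equations if
$$\big((g-c)^2F'\big)'=(g-c)^2F,\qquad F=e^{-z}\ \text{for }z\ge2,\qquad F(0)=0.$$
Solve the first two conditions as a system for $F$ and $(g-c)^2F'$. The value $F(0)$ is holomorphic in $c$, and it depends continuously on $g$ under bounded convergence in $L^1$. For $g=\mathbf 1_{(0,1)}$,
$$F(0)=e^{-1}\Big(\cosh1+\frac{c^2}{(1-c)^2}\sinh1\Big),$$
which has a zero with $\Im c>0$. By Hurwitz's theorem, some $g\in C_c^\infty((0,2))$ is unstable. Multiplying it by a constant, we may assume $|g|\le Me^{-w(0)}$.

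\emph{Nonlinear growth.} The vorticity $\omega$ of a perturbation $v$ of this flow solves
$$\partial_t\omega+g\partial_x\omega-g''v_2=-v\cdot\nabla\omega.$$
We work with vorticities supported in $z\le3$, for which $\|v\|_{H^{j+1}}\le C\|\omega\|_{H^j}$. On this subspace of $H^2$, the group generated by $g\partial_x$ grows polynomially, and the map $\omega\mapsto g''v_2$ is compact. Compact perturbations do not change the essential growth bound \cite[Section IV.2]{EN}. Hence the growth bound $\lambda>0$ of the linearized flow is the real part of an eigenvalue $\mu$. This yields a smooth linear solution $\omega_*=\Re(e^{\mu t+ik_*x}\hat\omega(z))$, with $k_*\ge1$, supported in $z\le2$.

Let $\omega$ be the nonlinear solution with datum $\alpha\omega_*(0)$, and put
$$\mathcal N^2=\sum_{i+j\le3}\kappa^{2j}\|\partial_x^i\partial_z^j\omega\|_{L^2}^2.$$
In the energy estimate, the commutators with $g\partial_x$ contribute $O(\kappa)\mathcal N^2$. For small fixed $\kappa$, and as long as the support stays in $z\le3$, we get
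$$\mathcal N'\le\tfrac\lambda2\mathcal N+C\|\omega\|_{H^2}+C\mathcal N^2,\qquad
\|\omega-\alpha\omega_*\|_{H^2}\le C\int_0^te^{3\lambda(t-s)/2}\mathcal N(s)^2\,ds.$$
A continuity argument now gives $\eta>0$, independent of $\alpha$, such that
$$\mathcal N\le C\alpha e^{\lambda t},\qquad\|\omega-\alpha\omega_*\|_{H^2}\le C\alpha^2e^{2\lambda t}\qquad\text{as long as }\alpha e^{\lambda t}\le\eta.$$
During this time particles move vertically by at most $C\eta<1$, so the support condition holds. After decreasing $\eta$, we obtain
$$\sup_{z\le3}|v_2(t_\alpha)|\ge c\eta,\qquad t_\alpha=\lambda^{-1}\log(\eta/\alpha).$$

\emph{Rescaling.} Since $w$ is nondecreasing, there are integers $n\to\infty$ with $w(k_*n)/n\to0$. Take $\alpha=n^{-1}e^{-w(k_*n)}$, and consider the Euler solutions
$$v^n(t,x,z)=(ge_1+v)(nt,nx,nz).$$
For large $n$, the datum $v^n(0)$ satisfies \eqref{H2} and the modified condition \eqref{H1}. The times $t_n=t_\alpha/n$ tend to zero, and $t_n\ge1/n$.

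Suppose that \eqref{bounds} held for these data, with fixed $T$ and $C$. Then \eqref{rate} would hold too. Letting $\nu\to0$ for fixed large $n$, we would get $|v^n_2(t_n)|\le Czt_n^{-\beta}$. On $z\le3/n$ this means $c\eta\le3Cn^{\beta-1}$, which is false for large $n$.
\end{proof}

\end{document}
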